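\documentclass{amsart}
\usepackage{geometry,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\IZ}{\mathbb Z}
\newcommand{\IF}{\mathbb F}
\newcommand{\IE}{\mathbb E}
\newcommand{\cM}{\mathcal M}

\title[Mutually orthogonal Latin squares of large order]{There exist $n^{2/11-\varepsilon}$ mutually orthogonal Latin squares of every large order $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is proved that for every $\varepsilon>0$ and all sufficiently large $n$ there are at least $n^{2/11-\varepsilon}$ mutually orthogonal Latin squares of order $n$. This replaces the exponents $1/14.8$ and $1/14.3$, obtained by Beth and Lu in the 1980s, by any exponent below $1/5.5$.
\end{abstract}

\maketitle

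For integers $k\ge3$ and $n\ge1$, a transversal design $TD(k,n)$ is a set $V$ of $n$ symbols together with a family $\mathcal B\subseteq V^k$ of \textit{blocks} such that, for any two coordinates $i\ne j$, every pair in $V^2$ equals $(B_i,B_j)$ for exactly one block $B$. Such a design is equivalent to $k-2$ mutually orthogonal Latin squares of order $n$. The largest number of such squares is denoted by $N(n)$, see the Handbook of Combinatorial Designs \cite[III.3]{HoCD}. Chowla, Erd\H os and Straus \cite{CES} proved that $N(n)\gg n^{1/91}$. After work of Rogers and Wang Yuan, the exponent was raised to $1/17$ by Wilson \cite{Wilson}, to $1/14.8$ by Beth \cite{Beth} and to $1/14.3$ by Lu \cite{Lu}. We know of no later improvement. Our result is the following.

\begin{theorem}
For every $\varepsilon>0$ and all sufficiently large $n$ we have $N(n)\ge n^{2/11-\varepsilon}$.
\end{theorem}

Erd\H os asked whether $N(n)\gg n^{1/2}$, see \cite[Problem 724]{Bloom}. The theorem falls short of that bound and does not decide his question.

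Hetman \cite{Hetman} obtained Steiner systems of previously undecided orders from difference families in non-cyclic Abelian groups. We also start from difference families in suitably chosen non-cyclic Abelian groups. For transversal designs these families are the classical difference matrices \cite[VI.17]{HoCD}. Let $V$ be a finite commutative ring with elements $c_1,\dots,c_k$ whose differences are invertible. In any two coordinates, the differences of the base blocks $(c_1y,\dots,c_ky)$, $y\in V$, cover $V$ exactly once. Hence their translates
\begin{equation}\label{eq:dev}
(x+c_1y,\dots,x+c_ky),\qquad x,y\in V,
\end{equation}
form a $TD(k,|V|)$. Call a positive integer \textit{rough} if it has no prime factor below $k$. We apply \eqref{eq:dev} to $\IZ_m$ with $m$ rough, and to $\IF_{2^j}\times\IF_p$ with $2^j\ge k$ and $p\ge k$ prime. The second ring has the non-cyclic additive group $\IZ_2^j\times\IZ_p$. The cyclic group of the same order has no difference matrix with three rows.

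Fix $k$. An \textit{$(m,h)$-design} has $m$ ordinary symbols and $h$ further symbols, which form the \textit{hole}. Its blocks are $k$-tuples which, in any two coordinates, cover no pair of symbols from the hole and cover every other pair exactly once. Thus an $(m,0)$-design is a $TD(k,m)$. We say that $m$ \textit{accepts} $h$ if an $(m,h)$-design exists. A \textit{subdesign of order $t$} is a set of blocks forming a $TD(k,t)$ on $t$ of the ordinary symbols. Filling the hole of an $(m,h)$-design with a $TD(k,h)$ gives a $TD(k,m+h)$. Deleting a subdesign of order $t$ from a $TD(k,v)$ shows that $v-t$ accepts $t$.

The next lemma consists of special cases of constructions of Wilson \cite{Wilson}, Wojtas, and Brouwer and van Rees, see \cite{BvR}.

\begin{lemma}\label{lem:W}
Let $t\ge k$ be a prime.
\begin{enumerate}
\item[(a)] If $m$ accepts $h_y$ for each $y\in\IF_t$, then $mt$ accepts $\sum_yh_y$. If $h_0=0$, the resulting design has a subdesign of order $m$. If each given $(m,h_y)$-design has a subdesign of order $1$, the resulting design can be chosen with a subdesign of order $t$.
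\item[(b)] If $m$ accepts $0,h_1,\dots,h_l$, where $l\le t-k$, then $m(t-1)$ accepts $m+h_1+\dots+h_l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let the given designs have a common set $O$ of ordinary symbols and disjoint holes. The new symbols are the elements of $\IF_t\times O$ and of these holes. Enumerate $\IF_t$ as $c_1,\dots,c_t$. To \textit{place} a design at $(x,y)\in\IF_t^2$ means to replace each $o\in O$ in coordinate $i$ of its blocks by $(x+c_iy,o)$.

(a) Place the $(m,h_y)$-design at $(x,y)$ for all $x,y$. Symbols $(z,o)$ and $(z',o')$ in coordinates $i\ne i'$ determine $(x,y)$ through $x+c_iy=z$ and $x+c_{i'}y=z'$. A symbol from a hole determines $y$, and a symbol $(z,o)$ in another coordinate then determines $x$. So we obtain a design whose hole is the union of the given holes. If $h_0=0$, the design placed at $(0,0)$ is a subdesign of order $m$. For the last assertion, name the symbols so that all given designs contain the same block $(o,\dots,o)$. Its copies form a subdesign on $\IF_t\times\{o\}$.

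(b) For $(x,y)\ne(0,0)$ there is at most one $j\in\{1,\dots,l\}$ with $x+c_{k+j}y=0$. Place the $(m,h_j)$-design at $(x,y)$ if there is such a $j$, and the $(m,0)$-design otherwise. Symbols $(z,o)$ and $(z',o')$ determine $(x,y)$ as before, and $(x,y)=(0,0)$ exactly when $z=z'=0$. A symbol $(z,o)$ in coordinate $i$ and a symbol of the $j$-th hole determine $(x,y)$ through $x+c_iy=z$ and $x+c_{k+j}y=0$, and $(x,y)=(0,0)$ exactly when $z=0$. So the new hole is the union of $\{0\}\times O$ and the given holes.
\end{proof}

\begin{remark}
Wilson's argument applies part (a) to a number $m$ accepting $0$ and $1$, which requires designs of two consecutive orders. We use instead two groups $\IZ_2^j\times\IZ_p$ and $\IZ_2^{j'}\times\IZ_{p'}$ with equally many elements outside their Sylow $2$-subgroups. Maynard's theorem supplies many such pairs of order about $k^2$. From them we obtain many numbers of size about $k^{7/2}$ accepting many holes (Proposition~\ref{prop:M}), then designs of almost all even orders near $k^{9/2}$ (Proposition~\ref{prop:even}), and finally designs of all orders near $k^{11/2}$.
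\end{remark}

From now on $0<\delta\le1/100$ is fixed, $k$ is sufficiently large, and
\[
L=\log k,\qquad Y=k^{3/2+\delta},\qquad Q=k^{2+\delta/2}.
\]
The letters $A,B$ denote arbitrary fixed positive numbers, and implied constants may depend on $\delta,A,B$. The letter $p$ always denotes a prime. We write $\mu,\varphi,\tau$ for the M\"obius, Euler and divisor functions. We put $e(x)=e^{2\pi ix}$ and write $C_s(x)=\sum^*_{a\bmod s}e(ax/s)$ for Ramanujan's sum, where the star restricts to $a$ coprime to $s$. A positive integer below $k^6$ has at most $32$ rough divisors, a fact we use several times.

Besides the Cauchy--Davenport theorem, we need the following known results.
\begin{enumerate}
\item[(A)] \textit{Maynard's theorem} \cite[Section 3]{Maynard}. There is an absolute constant $r$ such that, for any fixed distinct positive integers $a_1,\dots,a_r$, there are $\gg k/L^r$ integers $g\in[k,2k]$ for which at least two of the numbers $a_ig+1$ are prime.

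\item[(B)] \textit{The linear sieve} \cite[Chapters 11, 12]{FI}, with $\log Q/\log k>2$. Let $\mathcal P$ be a set of odd primes below $k$. There are weights $\lambda_q\in[-1,1]$, supported on squarefree $q\le Q$ composed of primes of $\mathcal P$, with two properties. First, $\nu(x)=\sum_{q\mid x}\lambda_q$ is at most $1$, and is at most $0$ if $x$ has a prime factor in $\mathcal P$. Second, $\sum_q\lambda_q\rho(q)\gg1/L$ uniformly for all multiplicative $\rho$ with $0\le\rho(p)\le1/(p-1)$.

\item[(C)] \textit{The large sieve} \cite[Chapter 7]{IK}. If a random integer $\zeta$ lies in an interval of length $Z\ge1$ and takes each value with probability at most $\beta$, then for $S\ge1$
\[
\sum_{s\le2S}\ \sideset{}{^*}\sum_{a\bmod s}|\IE\,e(a\zeta/s)|^2\ll(S^2+Z)\beta .
\]

\item[(D)] \textit{The mean value theorem} \cite[Theorem 9.1]{IK}. If $|a_m|\le1$, then
\[
\int_{-Z}^Z\Big|\sum_{m\le2X}a_mm^{-i\xi}\Big|^2d\xi\ll(Z+X)X .
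\]

\item[(E)] Let $\chi$ be a Dirichlet character of modulus at most $L^B$, and let $1_\chi$ be $1$ if $\chi$ is principal and $0$ otherwise. For $k\le x\le k^3$ and $|\xi|\le k^{10}$,
\[
\sum_{p\le x}\chi(p)p^{-i\xi}\log p=1_\chi\frac{x^{1-i\xi}}{1-i\xi}+O(xL^{-A}).
\]
This is the standard consequence of the Vinogradov--Korobov zero-free region \cite[Chapter 9]{Montgomery} and Siegel's theorem. The case $\xi=0$ is the Siegel--Walfisz theorem.
\end{enumerate}

For the weights in (B), put $\theta_s=\sum_{q:\,s\mid q}\lambda_q/q$. Then $\theta_s\ll L/s$, and $\theta_s=0$ unless $s\le Q$ is a squarefree product of primes of $\mathcal P$. Since $q^{-1}\sum_{s\mid q}C_s(x)$ is the indicator of $q\mid x$, we have
\begin{equation}\label{eq:nu}
\nu(x)=\sum_s\theta_sC_s(x).
\end{equation}
For $R\ge1$ and a positive integer $v$, define
\[
\mathfrak S_R(v)=\sum_{s\le R}\theta_s\frac{\mu(s)C_s(v)}{\varphi(s)} .
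\]

\begin{lemma}\label{lem:sieve}
There is $c=c(\delta)>0$ such that $\mathfrak S_R(v)\ge c/L-O(L^2\tau(v)/R)$. Moreover, for $H\ge1$ and all real $\alpha$,
\[
\sum_{H<h\le2H}e(\alpha h)\sum_{s>R}\theta_sC_s(h)\ll L^2(H/R+Q).
\]
\end{lemma}

\begin{proof}
Without the restriction $s\le R$, the sum defining $\mathfrak S_R(v)$ equals $\sum_q\lambda_q\rho(q)$, where $\rho(q)=q^{-1}\sum_{s\mid q}\mu(s)C_s(v)/\varphi(s)$. This function is multiplicative, with $\rho(p)=0$ if $p\mid v$ and $\rho(p)=1/(p-1)$ otherwise. So (B) applies. Since $|C_s(v)|\le\gcd(s,v)$ and $\varphi(s)\gg s/L$, the terms with $s>R$ contribute
\[
\ll L^2\sum_{g\mid v}g\sum_{s>R,\ g\mid s}s^{-2}\ll L^2\tau(v)/R .
\]

For the second assertion, note that the reduced fractions $a/s$ with $S<s\le2S$ are $(2S)^{-2}$-separated modulo $1$. Summing the geometric series in $h$, we find that these $s$ contribute
\[
\ll\frac LS\sum_{S<s\le 2S}\ \sideset{}{^*}\sum_{a\bmod s}\min\big(H,\|\alpha+a/s\|^{-1}\big)\ll\frac LS(H+S^2L).
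\]
Now sum over $S=2^iR\le Q$.
\end{proof}

The first family of designs comes from the pairs of groups described in Remark 1.

\begin{proposition}\label{prop:M}
There are a number $X\asymp k^2Y$ and a set $\cM\subseteq(X,1.01X]$ of rough integers, with $|\cM|\gg XL^{-r-3}$, that have the following property. Let $m\in\cM$, let $T\ge k^{1+\delta}/2$, let $p\ge T$ be prime and let $h\in[TY/4,TY/2]$ be an integer. Then there is an $(mp,h)$-design with a subdesign of order $m$.
\end{proposition}

\begin{proof}
\textit{The groups.} Put $W=\prod_{0<i<r}(2^i-1)$ and apply (A) to the forms $2^iWg+1$ with $0\le i<r$. Some pair $i<i'$ of indices gives two primes for $\gg k/L^r$ values of $g$. Put $b=2^{i'-i}$ and $w=b-1$, and let $\mathcal G$ be the set of the corresponding numbers $G=2^{i'}Wg$. Every $G\in\mathcal G$ satisfies $G\asymp k$ and $w\mid G$, and both $G+1$ and $G/b+1$ are primes exceeding $k$. Let $d=2^j$, where $j$ is least with $2^j\ge k$ and $j\equiv1\pmod{r!}$. Then $d\asymp k$ and $\gcd(d-1,w)=1$.

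Apply \eqref{eq:dev} to the rings
\[
\IF_d\times\IF_{G+1}\qquad\text{and}\qquad\IF_{bd}\times\IF_{G/b+1},
\]
whose orders are $dG+d$ and $dG+bd$, and delete the subdesigns on the first factors. This shows that $dG$ accepts both $d$ and $bd$. In both designs, any remaining constant block is a subdesign of order $1$.

Take primes $t\in(Y,1.4Y]$ and $y\in(1.5Y,2Y]$ with $t\equiv y\equiv1\pmod w$. Since $0\le(y-t)/w\le t$, the number $dy$ is a sum of $t$ terms equal to $d$ or $bd$. Lemma~\ref{lem:W}(a) gives a $(dGt,dy)$-design with a subdesign of order $t$. Fill its hole with the design on $\IF_d\times\IF_y$, and then delete that subdesign. We conclude that
\begin{equation}\label{eq:m}
m=(dG-1)t+dy\quad\text{accepts}\quad t .
\end{equation}
This $m$ is odd and congruent to $d-1$ modulo $w$, so it is coprime to $2w$. Also $m\asymp k^2Y$.

\textit{The sieve.} Choose $G,t,y$ independently and uniformly from the sets above. We claim that $m$ is rough with probability $\gg1/L$. Let $\mathcal P$ consist of the primes below $k$ that do not divide $2w$. It suffices to show that $\IE\,\nu(m)\gg1/L$. We split \eqref{eq:nu} at $R=L^B$, where $B$ is large.

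For $s\le R$ with $\theta_s\ne0$, the Siegel--Walfisz theorem for $t$ and $y$ gives
\[
\IE\,C_s(m)=\IE\,\frac{\mu(s)C_s(dG-1)}{\varphi(s)}+O(L^{-A}).
\]
So these $s$ contribute $\IE\,\mathfrak S_R(dG-1)+o(1/L)$. Counting divisors up to $\sqrt{dG}\ll k$, we get $\sum_{G\in\mathcal G}\tau(dG-1)\ll kL$, and hence $\IE\,\tau(dG-1)\ll L^{r+1}$. By Lemma~\ref{lem:sieve}, the contribution of $s\le R$ is $\gg1/L$.

For $R\le S\le Q$, let $\sum'$ denote summation over reduced fractions $a/s$ modulo $1$ with $S<s\le2S$ and $\theta_s\ne0$. Such $s$ are coprime to $dt$, so multiplication by $d$ or by $dt$ permutes these fractions. In the next estimates the exponents $O(1)$ do not depend on $B$. By (C),
\[
{\sum}'|\IE\,e(ady/s)|^2\ll L\,(1+S^2/Y).
\]
We also have
\[
{\sum}'|\IE\,e(a(dG-1)t/s)|^2\ll L^{O(1)}\min\Big(1+\frac{S^2}k,\ k+\frac{S^2}{kY}\Big).
\]
For the first bound in the minimum, use the Cauchy--Schwarz inequality to fix $t$, and apply (C) to $G$. For the second, apply (C) to $(dG-1)t$. This number is $O(k^2Y)$, so it has at most two prime factors above $Y$, and each of its values comes from at most two pairs $(G,t)$.

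By independence and the Cauchy--Schwarz inequality, the contribution of $S<s\le2S$ to $\IE\,\nu(m)$ is
\[
\ll\frac{L^{O(1)}}S\Big(1+\frac S{\sqrt Y}\Big)\min\Big(1+\frac S{\sqrt k},\ \sqrt k+\frac S{\sqrt{kY}}\Big).
\]
For $S\le k$, the first term of the minimum gives $L^{O(1)}(R^{-1}+k^{-1/4})$. For $k<S\le Q$, the second gives $L^{O(1)}\big(k^{-1/4}+Q/(Y\sqrt k)\big)\ll L^{O(1)}k^{-\delta/2}$. If $B$ is large enough, the sum over $S=2^iR$ is $o(1/L)$. This proves the claim.

\textit{The holes.} We now have $\gg kY^2L^{-r-3}$ triples $(G,t,y)$ for which $m$ is rough. The numbers $m$ and $t$ determine the triple, because $y=(m+t)/d-Gt$ lies in an interval shorter than $t$. Since $t\equiv-m\pmod d$, each $m$ comes from $O(Y/k)$ triples. The numbers $m$ that come from fewer than $Y/(kL^{r+4})$ triples account for only $O(kY^2L^{-r-4})$ triples. Hence there are $\gg k^2YL^{-r-3}$ rough numbers $m\asymp k^2Y$ each of which, by \eqref{eq:m}, accepts at least $Y/(kL^{r+4})$ primes in $(Y,2Y]$. A positive proportion of them lie in one interval $(X,1.01X]$. These form $\cM$.

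Let $m,T,p,h$ be as in the statement, and let $t_0$ be the largest of these primes accepted by $m$. The primes are distinct modulo $t_0$. By the Cauchy--Davenport theorem, $h$ is congruent modulo $t_0$ to a sum $h'$ of $O(kL^{r+4})=o(T)$ of them, with repetitions allowed. Then $h'<h$ and $(h-h')/t_0\le T/2$. So $h$ is a sum of fewer than $p$ numbers accepted by $m$. Being rough, $m$ also accepts $0$. Add zero terms, including $h_0=0$, and apply Lemma~\ref{lem:W}(a).
\end{proof}

To fill the holes of these designs we need to know how the products $mp$ are distributed. Put
\[
\sigma=\sum_{m\in\cM}\frac1m\gg L^{-r-3},\qquad f(z)=\sum_{m\in\cM,\ mp=z}\log p .
\]
We consider scales $U$ with
\begin{equation}\label{eq:U}
k^{1+\delta}\le U/X\le k^2 .
\end{equation}
On $[U/2,4U]$ the function $f$ is $O(L)$ and is supported on rough numbers. The next lemma follows from the usual Dirichlet polynomial argument for almost all short intervals.

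\begin{lemma}\label{lem:short}
Assume \eqref{eq:U}, and let $Uk^{-3}\le H\le U/k$, $s\le L^B$ and $\gcd(a,s)=1$. For all real $x\in[U/2,3U]$ outside a set of measure $O(UL^{-A})$,
\[
\Big|\sum_{\substack{x<z\le x+H\\ z\equiv a\ (\mathrm{mod}\ s)}}f(z)-\frac{\sigma H}{\varphi(s)}\Big|\le HL^{-A}.
\]
\end{lemma}

\begin{proof}
Let $A'$ be large in terms of $A$, and put $\eta=H/(UL^{A'})$, so that $\eta X\ge1$. Let $J=(U/(4X),4U/X]$. For a character $\chi$ modulo $s$, let $\pi$ be the measure with mass $\chi(p)\log p$ at each prime $p\in J$, minus $1_\chi$ times Lebesgue measure on $J$. Put
\[
P(\xi)=\int y^{-i\xi}\,d\pi(y),\qquad D(\xi)=\sum_{m\in\cM}\chi(m)m^{-i\xi},\qquad
\Delta(x)=\sum_{m\in\cM}\chi(m)\,\pi\big((x/m,e^\eta x/m]\big).
\]
The elements of $\cM$ are coprime to $s$, so for $U/2\le x\le3.5U$ we have
\[
\Delta(x)=\sum_{x<z\le e^\eta x}\chi(z)f(z)-1_\chi\sigma(e^\eta-1)x .
\]
Plancherel's theorem in the variable $\log x$ gives
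\[
\int_0^\infty|\Delta(x)|^2\frac{dx}x\ll\int_{-\infty}^{\infty}|D(\xi)P(\xi)|^2\min(\eta^2,\xi^{-2})\,d\xi .
\]
For $|\xi|\le k^{10}$ we have $P(\xi)\ll(U/X)L^{-A'}$ by (E). Applying (D) on dyadic ranges and using $\eta X\ge1$, we see that these $\xi$ contribute $O(\eta^2U^2L^{-2A'})$. For the other $\xi$, the trivial bound $P(\xi)\ll U/X$ and (D) give $O(U^2X^{-1}k^{-10})$, which is smaller.

Split $(x,x+H]$ into $O(L^{A'})$ intervals $(e^{j\eta}x,e^{(j+1)\eta}x]$ and a remainder of length $O(\eta U)$, on which we use $f\ll L$. Minkowski's inequality gives
\[
\int_{U/2}^{3U}\Big|\sum_{x<z\le x+H}\chi(z)f(z)-1_\chi\sigma H\Big|^2dx\ll UH^2L^{2-2A'} .
\]
The lemma follows from the orthogonality of characters and Chebyshev's inequality.
\end{proof}

The second family of designs covers almost all even orders.

\begin{proposition}\label{prop:even}
Assume \eqref{eq:U}, and put $T=U/(2X)$ and $H=TY/4$. All but $O(UL^{-A})$ even integers $v\in(U,2U]$ have the following properties.
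\begin{enumerate}
\item[(a)] For each choice of sign, there are $\gg\sigma H/L^2$ rough $h\in(H,2H]$ with $f(v\pm h)>0$.
\item[(b)] There is a $TD(k,v)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Note that $H\asymp U/k^2$ and $H\ge k^{5/2}$. Let $\mathcal P$ now consist of all odd primes below $k$. If $v$ is even and $f(v\pm h)>0$, then $h$ is odd. Since $f\ll L$, part (a) will follow from
\begin{equation}\label{eq:conv}
\sum_{H<h\le2H}\nu(h)f(v\pm h)\gg\sigma H/L .
\end{equation}
Split \eqref{eq:nu} at $R=L^B$, where $B$ is large in terms of $A$. Let $E(v)$ be the contribution of $s>R$ to the sum in \eqref{eq:conv}. It is a convolution, so Parseval's identity and Lemma~\ref{lem:sieve} give
\[
\sum_{U<v\le2U}|E(v)|^2\ll L^4(H/R+Q)^2\sum_{U/2\le z\le3U}f(z)^2\ll UH^2L^6/R^2 .
\]
Hence $|E(v)|\le\sigma H/L^2$ for all but $O(UL^{-A})$ values of $v$.

Apply Lemma~\ref{lem:short}, with a larger value of $A$, to all reduced classes of all moduli $s\le R$. Moving the endpoints of an interval by at most $1$ changes a sum of $f$ by $O(L)$. So, for all but $O(UL^{-A})$ integers $v$, the sum of $f(v\pm h)$ over those $h\in(H,2H]$ for which $v\pm h$ lies in any one of these classes is $\sigma H/\varphi(s)+O(H/R^3)$. We have $\sum^*_{a\bmod s}C_s(a-v)=\mu(s)C_s(v)$. Therefore the terms with $s\le R$ contribute
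\[
\sigma H\,\mathfrak S_R(v)+O(LH/R).
\]
Finally, $\tau(v)\le L^{A+1}$ for all but $O(UL^{-A})$ values of $v$, and then $\mathfrak S_R(v)\gg1/L$ by Lemma~\ref{lem:sieve}. This proves \eqref{eq:conv}.

By (a) we can write $v=mp+h$ with $m\in\cM$ and $h\in(H,2H]$ rough. Here $p\ge T$, so $mp$ accepts $h$ by Proposition~\ref{prop:M}. Filling the hole gives (b).
\end{proof}

It remains to pass from almost all even orders to all orders.

\begin{proof}[Proof of the theorem]
Given a large $n$, put
\[
k=\lfloor n^{1/(11/2+4\delta)}\rfloor,\qquad U=Xk^{1+\delta},\qquad K=\frac{2n}{3U}\asymp k^{1+2\delta}.
\]
Let $T$ and $H$ be as in Proposition~\ref{prop:even}, so that $X/H\asymp k^{1-\delta}$. We take $A$ large in terms of $r$. For each prime $t\in(K,1.01K]$ put $x_t=n/t\in[1.48U,1.5U]$. These points are $\gg U/K$ apart, so
\begin{equation}\label{eq:overlap}
\text{every real number is within distance $X$ of only $O(XK/U)$ points $x_t$.}
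\end{equation}

We first find many pairs $(M,t)$ such that $M$ is slightly smaller than $x_t$ and accepts a number close to $X$. By Lemma~\ref{lem:short} with modulus $1$, the sum of $f$ over $(x,x+0.2X]$ is at least $0.1\sigma X$ for all $x\in[U/2,3U]$ outside a set of measure $O(UL^{-A})$. By \eqref{eq:overlap}, this set contains the whole interval $[x_t+0.3X,x_t+0.5X]$ for only $O(KL^{-A})$ primes $t$. There are $\gg K/L$ primes $t$ in all. So there are $\gg\sigma XK/L^2$ triples $(m,p,t)$ with
\[
m\in\cM,\qquad x_t+0.3X<mp\le x_t+0.7X .
\]
For such a triple, $z=m(p-1)$ is even and lies in $(x_t-0.71X,\,x_t-0.3X)$. Each $z$ comes from $O(1)$ pairs $(m,p)$, since $m$ is a rough divisor of $z$. By \eqref{eq:overlap}, only $O(XKL^{-A})$ of the pairs $(z,t)$ have $z$ exceptional in Proposition~\ref{prop:even}.

For each remaining pair $(z,t)$, Proposition~\ref{prop:even}(a) gives $\gg\sigma H/L^2$ rough $h\in(H,2H]$ such that $M=z+h$ satisfies $f(M)>0$. A pair $(M,t)$ arises in this way from $O(H)$ values of $z$. We thus obtain
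\begin{equation}\label{eq:count}
\gg\sigma^2XK/L^4
\end{equation}
distinct pairs $(M,t)$. Each of them has the following properties.
\begin{enumerate}
\item[(i)] $M$ is rough, and it accepts $0$ and every integer in $[H,2H]$. Indeed, $M=m'p'$ with $m'\in\cM$ and $p'\ge T$ prime, so Proposition~\ref{prop:M} applies.
\item[(ii)] $M$ accepts the number $m\in(X,1.01X]$. Indeed, Proposition~\ref{prop:M} gives an $(mp,h)$-design with a subdesign of order $m$. Since $h$ is rough, we can fill the hole. Now delete the subdesign and note that $mp+h-m=M$.
\item[(iii)] The number $u=n-Mt=t(x_t-M)$ lies in $(0.29XK,\,0.72XK)$.
\end{enumerate}

Write $u=am+u_0$ with $a$ an integer and $m\le u_0<2m$, so that $0\le a\le0.72K$. Split $u_0$ into $\lfloor2u_0/(3H)\rfloor$ integer parts that are as equal as possible. Since $X/H\asymp k^{1-\delta}$, there are at most $k$ parts, and all of them lie in $[H,2H]$. So $u$ is a sum of at most $0.72K+k\le t-k$ numbers accepted by $M$.

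If $n$ is odd, add zero terms and use Lemma~\ref{lem:W}(a): the number $Mt$ accepts $v=u=n-Mt$. If $n$ is even, use Lemma~\ref{lem:W}(b): the number $M(t-1)$ accepts $v=M+u=n-M(t-1)$. In both cases $n-v$ accepts $v$, and $v$ is even. Since $M\ll U=o(XK)$, we also have $XK/4<v\le XK$.

Each $v$ comes from $O(1)$ pairs $(M,t)$, because $M$ is a rough divisor of $n-v<k^6$. By \eqref{eq:count}, we have found $\gg XKL^{-2r-10}$ different numbers $v$. The scales $XK/4$ and $XK/2$ satisfy \eqref{eq:U}. So, by Proposition~\ref{prop:even}(b), a $TD(k,v)$ exists for all but $O(XKL^{-A})$ of these numbers, and hence for at least one. Filling the hole with it gives a $TD(k,n)$. Therefore $N(n)\ge k-2$, and the theorem follows on taking $\delta$ small in terms of $\varepsilon$.
\end{proof}

\begin{remark}
Proposition~\ref{prop:even} with $k=\lfloor U^{1/(9/2+3\delta)}\rfloor$ also shows that $N(n)\ge n^{2/9-\varepsilon}$ for almost all even $n$. Since Siegel's theorem is used, the proof gives no explicit threshold for $n$.
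\end{remark}

\section*{Acknowledgement}

Non-cyclic Abelian groups are also the starting point in \cite{Hetman}. The difference matrices \eqref{eq:dev}, the constructions in Lemma~\ref{lem:W} and the analytic techniques in Lemmas~\ref{lem:sieve} and~\ref{lem:short} are classical. The idea of combining recursive constructions of Latin squares with a sieve is due to Chowla, Erd\H os and Straus \cite{CES}.

\end{document}
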